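\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\norm}[1]{\lVert #1\rVert}
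\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Threshold for small data scattering]
{The threshold power for small data scattering of nonlinear Schr\"odinger equations in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the focusing Schr\"odinger equation in $\R^d$ with the nonlinearity $|u|^au$ of short range order, $a>2/d$. It has been conjectured that small, smooth and localized data always give asymptotically free solutions. We show that this fails in every dimension $d\ge9$, for all short range powers below an explicit number $a_*(d)>4/(d+10)$. Consequently, the threshold power for small data scattering is $4/d+O(d^{-2})$, and not $2/d$. We construct small solutions which nearly vanish on many spheres at a late time. One high harmonic of the nonlinearity is then non-oscillating. It produces a slow wave of negative energy, which never disperses.
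\end{abstract}
\maketitle

\section{Introduction}
Our subject is the large time behavior of small solutions of the focusing equation
\begin{equation}\label{NLS}\tag{NLS}
 i\partial_tu+\tfrac12\Delta u+f(u)=0,\qquad f(u)=|u|^au,
\end{equation}
where $(t,x)\in\R^{1+d}$ and $0<a<4/d$. Each datum in $\Sigma=\{u_0\in H^1;\ |x|u_0\in L^2\}$ gives a global solution which is bounded in $H^1$ (see \cite{C}). Let $U(t)=e^{it\Delta/2}$. A solution is said to \emph{scatter} if $U(-t)u(t)$ converges in $L^2$ as $t\to\infty$. We say that \emph{small data scattering} holds if all data in some neighborhood of the origin of the Schwartz class give scattering solutions. This is a very weak form of the property, since one may ask for smallness of any number of derivatives and weights. We want to know for which powers it holds.

A free wave decays like $t^{-d/2}$, so the potential $|u|^a$ is expected to be integrable in time exactly when $a>2/d$. Scattering indeed fails for $a\le2/d$ (see \cite{St,B}). For the defocusing equation with $2/d<a<4/d$, all solutions with data in $\Sigma$ scatter \cite{TY}. It is a natural conjecture, recorded for instance in \cite[Section 1]{CN}, that small data scatter for all $a>2/d$, whatever the coefficient of the nonlinearity.

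The conjecture is true for $d\le3$ by \cite{CW,GOV,NO}. In higher dimensions, Cazenave and Weissler \cite{CW} proved small data scattering for $a>4/(d+2)$. The range was enlarged in \cite{GOV,NO}, and for $d\ge7$ it was extended in \cite{CCDW} to $a>8/(d+\sqrt{d^2+16d})$. See \cite{BFGV} for a recent treatment. For large $d$, all these bounds are about twice the conjectured value. The obstacle is that $f$ is not smooth at the origin, a fact which is also known to limit the regularity of local solutions \cite{CDW,PT}. Cazenave and Naumkin \cite{CN} obtained scattering for all $a>2/d$ in a class of solutions which never vanish.

We prove that most of the gap cannot be closed, and that the zeros of the solution are responsible. Let us describe the mechanism informally. Put $p=1+a$. Observe a wave at a late time $1/h$ on the spatial scale $1/h$, and write $y=hx$. It oscillates like $e^{i|y|^2/2h}$. Suppose that its profile is periodic in $\xi=n|y|^2$ and that $M=1/(2nh)$ is an integer. If the profile is $1-\cos\xi$, then the Fourier series expansion gives
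\[
 f\big(e^{iM\xi}(1-\cos\xi)\big)=\sum_{k\in\Z}g_ke^{i(M+k)\xi}.
\]
The term $k=0$ is the usual resonant part. The term $k=-M$ \emph{does not oscillate}, so it feeds waves at rest. For a fixed polynomial nonlinearity it would be absent when $M$ is large. Here $|g_k|$ decays only like $|k|^{-2p-1}$. The double zeros of the profile last for a time of order one, and the slow wave left behind has width $1/h$ and amplitude $h^{dp/2+2p+1}$. A soliton of this width has amplitude $h^{2/a}$. The slow wave is the larger of the two exactly when $\nu>0$ below.

\begin{assumption}\label{asmp}
The power satisfies $a>2/d$ and
\[
 \nu:=2-\frac{da}2-a\Big(2+\frac3p\Big)>0.
\]
Equivalently,
\[
 \frac2d<a<a_*(d):=\frac8{d+6+\sqrt{d^2+28d+100}}.
\]
\end{assumption}

The number $a_*(d)$ is the positive root of $(d+4)a^2+(d+6)a=4$. The above interval is nonempty if and only if $d\ge9$.

The zeros also emit fast waves, whose mass is far larger than that of the slow wave. They cause two difficulties. If $d$ is close to $9$, their interaction with the original wave is too large to be treated as an error in $L^2$. If $a$ is close to $4/d$, the same is true of their self-interaction as they focus at the origin. Both are handled by working in Sobolev spaces of negative order.

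\subsection{Main result}
We write $\jb{x}=(1+|x|^2)^{1/2}$ and $\norm{u}_{H^{m,m}}=\norm{\jb{x}^mu}_{H^m}$.

\begin{theorem}\label{thm}
Let $d\ge9$ and let $a$ satisfy Assumption \ref{asmp}. For every integer $m\ge1$ and every $\varepsilon>0$, there is a radial function $u_0\in C_c^\infty(\R^d)$ with $\norm{u_0}_{H^{m,m}}<\varepsilon$ such that the solution of \eqref{NLS} with $u(0)=u_0$ satisfies
\begin{equation}\label{nodecay}
 \liminf_{t\to\infty}\norm{u(t)}_{L^{a+2}}>0.
\end{equation}
In particular, $u$ does not scatter. The same conclusion holds for all radial data which are sufficiently close to $u_0$ in $\Sigma$.
\end{theorem}

Let $a_c(d)$ be the infimum of those $a_0$ for which small data scattering holds whenever $a_0<a<4/d$. Since $2+3/p<5$, we have $a_*(d)>4/(d+10)$. Together with \cite{CW}, the theorem determines $a_c(d)$ to leading order.

\begin{corollary}
For $d\ge9$,
\[
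 \frac4{d+10}<a_*(d)\le a_c(d)\le\frac4{d+2}.
\]
Thus $a_c(d)=4/d+O(d^{-2})$. The proportion of the interval $(2/d,4/d)$ on which small data scattering fails tends to one as $d\to\infty$.
\end{corollary}

\begin{remark}
Small solitons do not prove the theorem. If $\varphi$ is the ground state, then $\lambda^{2/a}\varphi(\lambda x)$ is unbounded in $H^{m,m}$ as $\lambda\to0$ once $m>2/a-d/2$. Our data are small also in the weighted norm which is invariant under scaling.
\end{remark}

\begin{remark}
The proof covers the whole range predicted by the above comparison of amplitudes. We do not prove that $a_c(d)=a_*(d)$, and we make no claim for $4\le d\le8$.
\end{remark}

Section \ref{sec:outline} reduces the theorem to three propositions and a trapping lemma. Section \ref{sec:key} collects the tools. The propositions are proved in Sections \ref{sec:carrier}--\ref{sec:short}, and the theorem in Section \ref{sec:main}. The appendix shows that the coefficient of the non-oscillating term is not zero.

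\section{Outline of the proof}\label{sec:outline}
Set $\alpha=da/2$ and $\beta=(d-1)a/2$. Assumption \ref{asmp} gives $a(2+3/p)<1$, and hence
\begin{equation}\label{exps}
 a<\tfrac14,\qquad1<\alpha<2-4a,\qquad0<\nu<1.
\end{equation}
We fix
\[
 \epsilon=\frac a{100},\qquad\sigma=\frac12+\epsilon,\qquad\theta=\frac12+2\epsilon,\qquad\frac1{q_1}=\frac12+4\epsilon.
\]
Then $\beta-p\theta>1/5$. By \eqref{exps}, we can also fix $\sigma_1,\sigma_2$ with
\begin{equation}\label{sigmas}
 \max(0,\alpha+2a-\tfrac32)<\sigma_1<\sigma_2<\min(\alpha-1,\tfrac12-a).
\end{equation}
Let $\cL=i\partial_t+\frac12\Delta$ and $J=x+it\nabla=U(t)xU(-t)$. These operators commute. We abbreviate
\[
 [w]=|w|+|Jw|,
\]
and denote the real differential of $f$ by $df$. Let $\psi\in C_c^\infty((-2,2))$ be even, nonincreasing on $[0,\infty)$, and equal to $1$ on $[-1,1]$. All solutions below are radial.

\subsection*{Parameters}
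There are three parameters. First, $\eta>0$ is fixed sufficiently small in terms of $d,a,m$. Next, $n$ is a large integer. Finally, $h>0$ is small in terms of $n$, with $1/(2nh)\in\Z$. We put
\[
 \delta=h^\eta,\qquad\ell=h^{1-\eta},\qquad\Lambda=(\log h)^2,\qquad A=h^{-2-3/p}.
\]
Constants denoted by $C$ do not depend on $n$ or $h$. The constants in $\lesssim$, $\approx$ and $O(\cdot)$ may depend on $n$ and on the number of derivatives, but not on $h$.

We work on the scale of the slow wave, and return to the original scale at the end. The large wave is described by the pseudo-conformal transform
\[
 (\cT g)(t,x)=A\Big(\frac ht\Big)^{d/2}e^{i|x|^2/2t}g(s,y),\qquad s=-\frac{h^2}t,\quad y=\frac{hx}t,
\]
for $s\in I:=[-\delta,0)$. We write $\cL$ also for the operator in the variables $(s,y)$. Then
\begin{equation}\label{T}
\begin{gathered}
 \norm{\cT g}_{L^2}=A\norm{g}_{L^2},\qquad J\cT g=\cT(ih\nabla g),\\
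 \cL\cT g=\frac{ds}{dt}\cT\cL g,\qquad f(\cT g)=\Theta(t)\cT f(g),
\end{gathered}
\end{equation}
where
\[
 \Theta(t)=h^{\nu+2\alpha-2}t^{-\alpha}=\gamma(s)\frac{ds}{dt},\qquad\gamma(s)=h^\nu|s|^{\alpha-2}.
\]
So \eqref{NLS} becomes $\cL g+\gamma f(g)=0$, and $\int_I\gamma\,ds\le Ch^\nu$.

\subsection*{The carrier wave}
Define the oscillatory integral
\begin{equation}\label{c}
 \fc=\iint_{\R^2}f(1+X^2+iT)e^{i(X+T/2)}\,dX\,dT
\end{equation}
by repeated integration by parts in $T$. We show in Appendix \ref{app} that $\fc\ne0$. Let $\omega_*(r)=A_0\exp(-1/((r-1)(2-r)))$ for $1<r<2$, and $\omega_*=0$ elsewhere. The slow wave will be
\[
 Q(x)=i\fc|x|^{-2}\omega_*(|x|)^p\in C_c^\infty(\R^d).
\]
We fix $A_0$ so large that
\[
 E(Q):=\frac12\norm{\nabla Q}_{L^2}^2-\frac2{p+1}\norm{Q}_{L^{p+1}}^{p+1}<0.
\]
Put $\omega_0=(\pi/n)^{1/p}\omega_*$. Let $Z=\{r_l\}$ be the set of $r\in(1,2)$ with $nr^2\in2\pi\Z$. With $r=|y|$ and $\tau=s+h$, define
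\[
 \rho=\big(\dist(r,Z)^2+|\tau|+h^2\big)^{1/2},\qquad
 \vartheta=\psi\Big(\frac\tau{\ell^2}\Big)\sum_l\psi\Big(\frac{r-r_l}\ell\Big).
\]
Let $\cO=\{3/4\le|y|\le9/4\}$ and $\Omega=\{(t,x);\ hx/t\in\cO\}$.

The first proposition gives a wave which solves the equation very accurately, except near the points where it almost vanishes.

\begin{proposition}\label{P1}
There is a smooth radial function $b$ on $I\times\R^d$, supported in $I\times\cO$, with the following properties for all $j\ge0$.
\begin{enumerate}
\item[(i)] $\cL b+\gamma f(b)=\gamma\vartheta f(b)+e_0$, where $\norm{e_0}_{L^1(I;H^1)}\lesssim h^d$. Moreover, $|\nabla^jb(-\delta)|\lesssim1$.
\item[(ii)] $|(h\nabla)^jb|\lesssim1$ and $h|\nabla b|\lesssim|b|+h^{da}|b|^{1-a}$.
\item[(iii)] On the part of $\supp\vartheta$ near $r=r_l$,
\[
 b=h^2\omega_0(r_l)(1+X^2+iT)(1+O(h^{\nu/2})),
\]
where $X=r_l(r-r_l)/h$ and $T=r_l^2\tau/h^2$.
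\item[(iv)] The potential $V=df(b)$ is smooth and satisfies
\begin{gather*}
 |(h\nabla)^jV|\lesssim1,\qquad|(h\nabla)^j\partial_sV|\lesssim h^{-2d}(1+\gamma),\qquad\norm{V(s)}_{H^\sigma}\lesssim\Lambda,\\
 |\nabla V|\lesssim\Lambda\rho^{-1},\qquad|\nabla^2V|+|\partial_sV|\lesssim\Lambda^2\rho^{-2}+\gamma.
\end{gather*}
\end{enumerate}
\end{proposition}

Put $B=\cT b$, $\cV=df(B)$, $S=\vartheta f(B)$ and $E_0=\frac{ds}{dt}\cT e_0$. Then $u=B+w$ solves \eqref{NLS} if and only if
\begin{equation}\label{weq}
 \cL w+f(w)+\cV w+\cM(w)=-S-E_0,
\end{equation}
where $\cM(w)=f(B+w)-f(B)-df(B)w-f(w)$.

\subsection*{The radiated wave}
We use the norms
\begin{gather*}
 \norm{\varphi}_{\cH}=\norm{\jb{x}^{20d}\varphi}_{H^{-\sigma}},\qquad
 \norm{w}_Y=\norm{|x|^{-\theta}w}_{L^{q_1}_tL^2_x},\\
 \norm{R}_{\mu,t}=t^{d/2}\norm{[R](t)}_{L^\infty(|x|\le1+t)}+\norm{\jb{x/t}^{-\mu}[R](t)}_{L^2}.
\end{gather*}
Let $w_1$ be the solution of the real-linear problem
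\[
 \cL w_1+\cV w_1=-S,\qquad w_1(h/2)=0,
\]
and set $R_0=w_1-U(t)Q$. The second proposition says that the source $S$ produces $Q$.

\begin{proposition}\label{P2}
There are $c>0$, constants $C_n$, and a sequence $\varepsilon_n\to0$ such that
\[
 \norm{[R_0]}_{Y(h/2,1)}+\sup_{t\ge2h}\norm{U(-t)R_0(t)}_{\cH}\le\varepsilon_n+C_nh^c.
\]
\end{proposition}

From here on, we let $h=h_n$ tend to zero so fast that each of the finitely many quantities which we bound by $O(h^c)$, $c>0$, tends to zero. The symbol $o(1)$ refers to $n\to\infty$. Let $W_*$ be the solution of \eqref{NLS} with $W_*(0)=Q$.

\begin{proposition}\label{P3}
There is $t_1\in(0,1)$, independent of $n$, with the following property. Let $u=\cT(b+v)$ be a radial solution of \eqref{NLS} in $\Sigma$ such that $\norm{v(-\delta)}_{H^1}\le h^d$. Then
\[
 u=B+R_0+R_1+W\qquad(t\ge t_1),
\]
where $R_1$ is a radial free wave with $[R_1]\in L^\infty_tL^2_x$, and
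\[
 \sup_{t\ge t_1}\norm{R_1}_{\sigma_2,t}+\norm{[W-W_*](t_1)}_{L^2}=o(1).
\]
\end{proposition}

The last ingredient shows that negative energy prevents dispersion, even in the presence of a force. We write $\norm{W}_{*,t}=\norm{W}_{L^2}+t^{-1}\norm{J(t)W}_{L^2}$.

\begin{lemma}\label{trap}
Let $t_1>0$ and let $W_1\in\Sigma$ be radial with $E(W_1)<0$. There is $\varepsilon_0>0$ such that the following holds. Let $W$ be radial, with $W,JW\in C([t_1,\infty);L^2)\cap L^2_{\rm loc}L^{2d/(d-2)}$. Suppose that $e=\cL W+f(W)$ satisfies
\[
 \norm{e(t)}_{*,t}\le\Psi(t)(1+\norm{W(t)}_{*,t}),\qquad
 \int_{t_1}^\infty\Psi\,dt+\norm{W(t_1)-W_1}_{*,t_1}\le\varepsilon_0.
\]
Then $\sup_{t\ge t_1}\norm{W(t)}_{L^2}<\infty$ and $\inf_{t\ge t_1}\norm{W(t)}_{L^{p+1}}>0$.
\end{lemma}

\section{Key estimates}\label{sec:key}
We use the Strichartz estimates \cite{KT} freely. Recall that $u$ and $Ju$ belong to all Strichartz spaces, locally in time, if $u$ is a solution in $\Sigma$.

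\subsection{Weighted estimates for linear waves}
For $2\le q\le\infty$ and $1/q<\mu<d/2$,
\begin{equation}\label{Kato}
 \norm{|x|^{-\mu}U(t)\varphi}_{L^q_tL^2_x}\le C\norm{|\nabla|^{\mu-2/q}\varphi}_{L^2}.
\end{equation}
The case $q=2$ is the smoothing estimate of \cite{KY,BK,V}. The case $q=\infty$ is Hardy's inequality, which holds for $0\le\mu<d/2$. The other cases follow by interpolation. On a time interval of length at most one, $|\nabla|$ may be replaced by $\jb{\nabla}$, because Hardy's inequality applies to the low frequencies.

Define $q_2,q_3>2$ by $2/q_2=\sigma_1+\sigma_2$ and $2/q_3=1-5a/2$, and put
\begin{align*}
 \norm{z}_{\widetilde Y}&=\norm{|x|^{-\sigma_2}z}_{L^{q_2}L^2},\\
 \norm{G}_{N_\mu}&=\norm{|x|^{\mu+2/q_3}G}_{L^{q_3'}L^2(|x|\le1/4)}+\norm{G}_{L^1L^2(|x|\ge1/4)}.
\end{align*}

\begin{lemma}\label{duhamel}
If $\cL z=G$ on an interval $[t_0,t']\subset[0,1]$, then
\begin{align*}
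 \norm{z}_Y+\norm{z}_{\widetilde Y}+\norm{z}_{L^\infty H^{-\sigma_1}}&\le C\big(\norm{z(t_0)}_{L^2}+\norm{G}_{N_{\sigma_1}}\big),\\
 \norm{z}_{L^\infty L^2}+\norm{|x|^{-1}z}_{L^2L^2}&\le C\big(\norm{z(t_0)}_{L^2}+\norm{G}_{N_0}\big).
\end{align*}
\end{lemma}
\begin{proof}
The dual of \eqref{Kato} gives $\norm{\int U(-t)G\,dt}_{H^{-\mu}}\le C\norm{G}_{N_\mu}$ for $\mu=0,\sigma_1$. Since $q_1<2$, $\theta-1<-\sigma_1$ and $\sigma_2-2/q_2=-\sigma_1$, estimate \eqref{Kato} also shows that $U(t)$ maps $H^{-\sigma_1}$ into $Y\cap\widetilde Y$. The retarded estimates, with time exponents $2$, $q_2$ and $\infty$, follow from the Christ--Kiselev lemma \cite{CK}, because $q_3'<2$.
\end{proof}

\begin{lemma}\label{free}
Let $t_*>0$.
\begin{enumerate}
\item[(i)] For $1/q=1/2+7\epsilon/2$, we have $\norm{|x|^{-\theta}[U(t)\varphi]}_{L^q(0,1;L^2)}\le C\norm{\varphi}_{\cH}$.
\item[(ii)] For $t\ge t_*$, we have $\norm{U(\cdot)\varphi}_{\theta,t}\le C\norm{\varphi}_{\cH}$.
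\item[(iii)] Let $G$ be supported in $[0,t_*/2]\times\{|x|\le1\}$, and let $R(t)=\int U(t-t')G(t')\,dt'$. For $t\ge t_*$,
\[
 t^{d/2}\norm{R(t)}_{L^\infty}+\norm{\jb{x/t}^{-\sigma_2}R(t)}_{L^2}\le C\big(\norm{G}_{L^1_{t,x}}+\norm{R(t)}_{H^{-\sigma_1}}\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P_\lambda$, $\lambda=1,2,4,\dots$, be the inhomogeneous Littlewood--Paley projections. For $\lambda\ge2$, non-stationary phase shows that the kernel of $U(t)P_\lambda$ is bounded by
\begin{equation}\label{kernel}
 C_j\lambda^d(\lambda^2t)^{-j}\qquad\text{on }|x|\le\lambda t/8,
\end{equation}
and the same holds for slightly enlarged projections.

Let $\norm{\varphi}_{\cH}=1$, and let $\varphi_\lambda$ be $P_\lambda\varphi$ or $P_\lambda(x\varphi)$. Then $\norm{\jb{x}^{19d}\varphi_\lambda}_{L^2}\le C\lambda^\sigma$. Split $\varphi_\lambda$ at $|x|=\lambda t/16$. We apply \eqref{kernel} to the inner part and the dispersive estimate to the outer part. For $\lambda\ge2$ and $\lambda t\ge1$, this gives
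\begin{equation}\label{out}
 \norm{U(t)\varphi_\lambda}_{L^\infty(|x|\le\lambda t/16)}\le Ct^{-d/2}(\lambda t)^{-18d}\lambda^\sigma.
\end{equation}

For (i), the interval $t\le\lambda^{-9/10}$ contributes at most $C\lambda^{-63\epsilon/20}\lambda^{\theta-1+\sigma}=C\lambda^{-3\epsilon/20}$, by H\"older's inequality and \eqref{Kato}. For larger $t$, the region $|x|\le\lambda t/16$ contributes at most $C\lambda^{-1}$ by \eqref{out}. Its complement contributes at most $C\lambda^{\sigma-\theta}$, since $\theta q<1$. These bounds are summable.

For (ii) and (iii), bounded $\lambda$ are covered by the dispersive estimate and the conservation of the $L^2$ norm. For large $\lambda$, the ball $|x|\le\lambda t/16$ contains $\{|x|\le1+t\}$, and there we use \eqref{out} or \eqref{kernel}. Outside this ball, the weight gives the summable factor $\lambda^{\sigma-\theta}$ in (ii) and $\lambda^{\sigma_1-\sigma_2}$ in (iii). The $L^\infty$ bound in (iii) is the dispersive estimate.
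\end{proof}

\subsection{Estimates on nonlinearity}
Since $|\nabla|w||\le t^{-1}|Jw|$, a radial function satisfies
\begin{equation}\label{radial}
 r^{d-1}|w(r)|^2\le C\int_{r\le|x|\le2r}|w|\big(r^{-1}|w|+t^{-1}|Jw|\big)\,dx.
\end{equation}
The differential $df$ is H\"older continuous of order $a$, and $J$ acts on $f$ as a derivative. Hence
\begin{equation}\label{diff}
\begin{aligned}
 |f(W+R)-f(W)|&\le C(|W|^a+|R|^a)|R|\le C|R|^a(|W|+|R|),\\
 |J(f(W+R)-f(W))|&\le C(|W|^a+|R|^a)|JR|+C|R|^a|JW|.
\end{aligned}
\end{equation}

\begin{lemma}\label{product}
Let $w$ be radial. On a subinterval of $[h/2,t']$ with $t'\le1$, put $y_w=(\norm{w}_Y\norm{[w]}_Y)^{a/2}$. Then, for some $c>0$,
\begin{align}
 \norm{|w|^ag}_{N_{\sigma_1}}&\le Ct'^{a/5}y_w\norm{g}_Y,\label{pr1}\\
 \norm{1_\Omega|w|^ag}_{L^1L^2}&\le Ch^cy_w\norm{g}_Y,\label{pr2}\\
 \norm{1_{|x|\le1/4}|w|^ag}_{N_0}&\le Ct'^{a/5}y_w\norm{|x|^{2a-1}g}_{L^2L^2(|x|\le1/4)}.\label{pr3}
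\end{align}
\end{lemma}
\begin{proof}
By \eqref{radial}, for $t\le1$,
\[
 |w|^a\le Ct^{-a/2}|x|^{-\beta}\jb{x}^{a\theta}\big(\norm{|x|^{-\theta}w}_{L^2}\norm{|x|^{-\theta}[w]}_{L^2}\big)^{a/2}.
\]
Near the origin we use $\beta-2/q_3=\alpha+2a-1$, which is less than both $\sigma_1+\theta$ and $1-2a$. For $|x|\ge1/4$ we use $|x|^{-\beta}\jb{x}^{a\theta}\le C|x|^{-\theta-1/5}$. On $\Omega$ this gives the additional factor $(h/t)^{1/5}$. Since $1/q_3'-p/q_1-a/2\ge a/5$, H\"older's inequality in time proves all three estimates.
\end{proof}

\begin{lemma}\label{Mlem}
Let $b$ be as in Proposition \ref{P1}. The functions $\cV w$ and $\cM(w)$ are supported in $\Omega$, and
\begin{gather*}
 |\cV w|\lesssim\Theta|w|,\qquad|\cM(w)|\lesssim\min(\Theta,|w|^a)|w|,\\
 [\cV w]\lesssim\Theta[w],\qquad[\cM(w)]\lesssim\min(\Theta,|w|^a)[w]+\cE,
\end{gather*}
where $\cE=h^d\Theta|\cT1_{\cO}|$. Moreover, $\norm{\cE}_{L^1L^2}+\norm{[E_0]}_{L^1L^2}\lesssim h$.
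\end{lemma}
\begin{proof}
The bounds on $\cV w$ follow from Proposition \ref{P1} (iv). Write $w=\cT v$. Then $|w|^a=\Theta|v|^a$ and $\cM(w)=\Theta\cT M$, where $M=f(b+v)-f(b)-df(b)v-f(v)$. Separating the cases $|v|\le|b|/2$ and $|v|>|b|/2$, we find
\begin{align*}
 |M|&\le C\min(|b|,|v|)^a|v|,\\
 |df(b+v)-df(b)-df(v)|&\le C\min(|b|,|v|)^a,\\
 |df(b+v)-df(b)-d^2f(b)v|&\le C|b|^{-1}\min(|b|,|v|)^a|v|.
\end{align*}
The last two expressions are the coefficients of $\nabla v$ and $\nabla b$ in $\nabla M$. Proposition \ref{P1} (ii) now gives
\[
 h|\nabla M|\lesssim\min(1,|v|^a)(|v|+h|\nabla v|)+h^{da}|v|,
\]
and $h^{da}|v|\le\min(1,|v|^a)|v|+h^d$. The last assertion follows from $Ah^d\le h$.
\end{proof}

\subsection{A regularizing operator}
The carrier wave is very small near the edges of its support, and we have to keep it away from zero there. Put $\omega(y)=\omega_0(|y|)+h^d$. With $\varkappa=(r-1)(2-r)$, we have $|\partial_r^j\omega_0|\lesssim\varkappa^{-2j}\omega_0$. Separating the cases $1/\varkappa\le2d|\log h|$ and $1/\varkappa>2d|\log h|$, we obtain
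\begin{equation}\label{omega}
 |\nabla^j\omega|\lesssim\Lambda^j\omega.
\end{equation}
The free group respects this weight after a suitable frequency cutoff. Define
\[
 \cK(s)=\psi(|\nabla|/K(s)),\qquad K(s)=\frac{h^{\eta/4}}{|s|+h}.
\]
Time-dependent regularizing operators of this type were used for the final state problem in \cite{HWN,MM}.

\begin{lemma}\label{weight}
For $-\delta\le s'\le s<0$ and $0\le\kappa\le3$,
\[
 \norm{\omega^{-1}U(s-s')\cK(s')(\omega g)}_{H^\kappa}\lesssim\Lambda^3\norm{g}_{H^\kappa}.
\]
\end{lemma}
\begin{proof}
We have $|s-s'|K(s')+K(s')^{-1}\le Ch^{\eta/4}$. So the kernel of $U(s-s')\cK(s')$ is $O(h^{-d}(h^{\eta/4}/|y|)^j)$ for every $j$. Its part in $|y|\ge h^{\eta/8}$ has $L^1$ norm $O(h^d)$, which is acceptable since $h^d\le\omega\lesssim1$. The remaining part is bounded on $L^2$ and moves supports by at most $h^{\eta/8}$. By \eqref{omega}, $\omega$ is comparable to a constant on every ball of radius $Ch^{\eta/8}$. A decomposition into cubes of side $h^{\eta/8}$ proves the case $\kappa=0$, without the factor $\Lambda^3$. The case $\kappa=3$ follows from the Leibniz rule and \eqref{omega}, and the others by interpolation.
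\end{proof}

\section{Proof of Proposition \ref{P1}}\label{sec:carrier}
On $\cO$, Sobolev norms of radial functions are equivalent to one-dimensional Sobolev norms in $r$. We use this without further comment.

\emph{Step 1. The free part.}
Let $\phi$ be a smooth function on $(0,\infty)$ which equals $n^{-2}\sin^2(nr^2/2)$ on $[1,2]$ and is positive elsewhere. It exists because $\pi$ is irrational. Its zero set is $Z$, and $\phi=r_l^2(r-r_l)^2+O(|r-r_l|^3)$. Let $\chi_1\in C_c^\infty(\R^d\setminus\{0\})$ be radial and equal to $1$ near $\cO$, and put
\[
 \mathsf b_0=\omega^{-1}U(\tau)\big(\chi_1\omega(\phi+h^2)\big).
\]
Since $|\tau|\le h^\eta$, we may replace $U(\tau)$ here by a Taylor polynomial in $\tau\Delta$ of high degree. The remainder is $O(h^{2d})$ in every Sobolev space before the division by $\omega$. By \eqref{omega}, it follows that $\mathsf b_0\to\phi$ in $C^\infty(\cO)$ as $h\to0$, uniformly on $I$. Near $r_l$ the weight $\omega$ is bounded below, and Taylor's formula gives
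\begin{equation}\label{b0}
 \mathsf b_0=h^2+r_l^2\big((r-r_l)^2+i\tau\big)+O(\rho^3).
\end{equation}
Consequently,
\begin{equation}\label{b0bd}
 |\mathsf b_0|\approx\rho^2,\qquad|\partial_r^j\mathsf b_0|\lesssim\rho^{2-j}\qquad\text{on }I\times\cO.
\end{equation}

\emph{Step 2. A fixed point.}
Choose a radial cutoff $\chi_0\ge0$, supported in the interior of $\cO$ and equal to $1$ for $1\le r\le2$, all of whose positive powers are smooth. Put $\zeta=\chi_0-\vartheta$. Then $|\partial_r^j\zeta|\lesssim\rho^{-j}$, and $\rho\ge\ell$ on $\supp\zeta$. Let $\kappa=5/2+a$, and let $\cX$ be the space of radial $\mathsf g\in C(I;H^\kappa)$ with finite norm
\[
 \norm{\mathsf g}_{\cX}=\sup_I\norm{\mathsf g(s)}_{H^\kappa}+\sup_{I\times\cO}\rho^{-2}|\mathsf g|.
\]
Since $\kappa>5/2$, we have $|\partial_r^2\mathsf g|\lesssim\norm{\mathsf g}_{\cX}$ on $\cO$. Interpolation on intervals of length $\approx\rho$ gives $|\partial_r\mathsf g|\lesssim\rho\norm{\mathsf g}_{\cX}$.

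We claim that $\mathsf g\mapsto\zeta f(\mathsf b_0+\mathsf g)$ is bounded and Lipschitz from a small ball of $\cX$ into $\cX$, uniformly in $h$. The pointwise part is clear from \eqref{b0bd}. For the other part, fix $s$ and take a partition of unity subordinate to intervals on which $\rho$ is comparable to the length $\varrho$ of the interval. There are $O(1)$ intervals of each dyadic length. Rescale one of them to unit length. Then $\varrho^{-2}\mathsf b_0$ is bounded in $C^\infty$ and bounded away from zero. The $H^\kappa$ norm of $\varrho^{-2}\mathsf g$ is $O(\norm{\mathsf g}_{\cX})$, since its top seminorm carries the factor $\varrho^{\kappa-5/2}$. As $f$ is smooth away from zero, the composition is bounded and Lipschitz in $H^\kappa$. Scaling back produces the factor $\varrho^{2p+1/2-\kappa}=\varrho^a$, which is summable. This proves the claim. The same argument, with the factor $\varrho^{2a+1/2-\sigma}$, gives
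\begin{equation}\label{dfHs}
 \norm{\chi_0^a\,df(\mathsf b_0+\mathsf g)}_{H^\sigma}\lesssim1.
\end{equation}

For $\mathsf G\in\cX$ supported in $I\times\cO$, let
\begin{equation}\label{g}
 g(s)=i\int_{-\delta}^sU(s-s')\gamma(s')\cK(s')(\omega^p\mathsf G)(s')\,ds'+U(\tau)\varphi.
\end{equation}
Here $\varphi$ is the linear combination of fixed radial bump functions, two near each $r_l$, for which
\begin{equation}\label{shoot}
 g=\partial_rg=0\qquad\text{at }\tau=0,\ r\in Z.
\end{equation}
By Lemma \ref{weight}, the coefficients of $\varphi$ and $\norm{\omega^{-1}g}_{L^\infty H^\kappa}$ are $O(h^\nu\Lambda^6\norm{\mathsf G}_{\cX})$. For the term $U(\tau)\varphi$ we have used a Taylor polynomial again. This bounds $\rho^{-2}\omega^{-1}|g|$ away from $Z$. By \eqref{shoot}, it does so near $Z$ as well when $\tau=0$.

For other times, note that $\cK$ is a convolution on the scale $K^{-1}\le Ch^{-\eta/4}\rho$ and that $\rho$ is Lipschitz in $y$. Hence, near $Z$,
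\[
 |\partial_sg|\le\tfrac12|\Delta g|+\gamma|\cK(\omega^p\mathsf G)|\lesssim\big(h^\nu\Lambda^6+h^{-\eta/2}\gamma\rho^2\big)\norm{\mathsf G}_{\cX}.
\]
We integrate from $\tau=0$, using that $\rho$ increases with $|\tau|$, and obtain
\[
 \norm{\omega^{-1}g}_{\cX}\lesssim h^{\nu-\eta}\norm{\mathsf G}_{\cX}.
\]
By the contraction principle, there is $g=\omega\mathsf g$ with $\norm{\mathsf g}_{\cX}\le h^{\nu/2}$ which satisfies \eqref{g} with $\mathsf G=\zeta f(\mathsf b_0+\mathsf g)$. The function $\tilde b=\omega(\mathsf b_0+\mathsf g)$ is smooth, and
\[
 \cL\tilde b+\gamma\cK(\zeta f(\tilde b))=0,\qquad|\tilde b|\approx\omega\rho^2\ \text{ on }I\times\cO.
\]
Furthermore, $\tilde b(-\delta)$ is bounded in the Schwartz class.

\emph{Step 3. Removal of $\cK$.}
The function $k(s)=(\ell^2+\max(-\tau,0))^{-1/2}$ is nondecreasing, $k\ge\Lambda$, and $\rho\gtrsim1/k$ on $\supp\zeta$. Put $\norm{g}_{(j,s)}=\norm{\jb{\nabla/k(s)}^jg(s)}_{L^2}$. Cover $\supp\zeta(s)$ by boundedly overlapping intervals of length $\approx1/k$. On each of them $\omega\rho^2$ is comparable to a constant $\mu\lesssim1$. After rescaling to unit length, $\omega\mathsf b_0/\mu$ is bounded in $C^\infty$ and bounded away from zero, while $g/\mu$ is small in $L^\infty$. Moser's inequality gives $\norm{\zeta f(\tilde b)}_{H^j}\lesssim\mu^p+\mu^a\norm{g}_{H^j}$ on the rescaled interval. Summing the squares, we get
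\[
 \norm{\zeta f(\tilde b)}_{(j,s)}\lesssim1+\norm{g}_{(j,s)}.
\]
Since $k$ is nondecreasing, \eqref{g} and Gronwall's lemma yield
\begin{equation}\label{high}
 \norm{g}_{(j,s)}+\norm{\zeta f(\tilde b)}_{(j,s)}\lesssim1\qquad\text{for every }j.
\end{equation}
Separating the cases $|s|\ge2h$ and $|s|\le2h$, we see that $k/K\le Ch^{\eta/4}$. Therefore $(1-\cK)(\zeta f(\tilde b))$ is smaller than any power of $h$ in every Sobolev space.

By \eqref{high} and $hk\le h^\eta$, we have $|(h\partial_r)^jg|\lesssim h^{j\eta-1}\lesssim\omega\rho^2$ on $\cO$ for large $j$. We interpolate this with $|g|\le\omega\rho^2$ on intervals of length $h$ and use \eqref{b0bd}. The result is
\begin{equation}\label{sym}
 |(h\nabla)^j\tilde b|\lesssim|\tilde b|\qquad\text{on }I\times\cO,\text{ for every }j.
\end{equation}

\emph{Step 4. Conclusion.}
Set $b=\chi_0\tilde b$. Then
\[
 e_0=\tfrac12\big(\Delta(\chi_0\tilde b)-\chi_0\Delta\tilde b\big)+\gamma(\chi_0^p-\chi_0^2)f(\tilde b)+\gamma\chi_0(1-\cK)(\zeta f(\tilde b)).
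\]
The first two terms are supported where $\omega=h^d$, so (i) holds. Part (ii) follows from \eqref{sym} and $|\nabla\chi_0|\le C\chi_0^{1-a}$. Part (iii) follows from \eqref{b0} and the bound on $\mathsf g$.

Finally, $V=\chi_0^a\,df(\tilde b)=\chi_0^a\omega^a\,df(\mathsf b_0+\mathsf g)$. The spatial bounds in (iv) follow from \eqref{sym}, \eqref{dfHs}, \eqref{omega}, \eqref{b0bd} and the bounds on $\partial_r\mathsf g$ and $\partial_r^2\mathsf g$. On $\cO$, the equation gives $|\partial_s\tilde b|\lesssim\Lambda^2\omega+\gamma|\tilde b|$, and with \eqref{high} it gives $|(h\nabla)^j\partial_s\tilde b|\lesssim h^{-3}(1+\gamma)$. Since $|\tilde b|\gtrsim h^{d+2}$, the two bounds on $\partial_sV$ follow. \qed

\section{Proof of Proposition \ref{P2}}\label{sec:rad}
On $\supp\vartheta$ we have $|b|\lesssim\ell^2$, $t=h+O(\ell^2)$ and $|x|=r_l+O(h^{1-2\eta})$. Since $A^p=h^{-2p-3}$, it follows that
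\begin{equation}\label{S}
 \norm{S}_{L^1_{t,x}}\lesssim h^{-6\eta},\qquad\norm{S}_{L^1L^2}\lesssim h^{-1/2-6\eta}.
\end{equation}
Radial functions in $H^\mu$, $\mu>1/2$, are bounded away from the origin. By duality,
\begin{equation}\label{S2}
 \norm{S}_{L^1H^{-\mu}}\lesssim h^{-6\eta}\qquad(\mu>1/2).
\end{equation}

\emph{Step 1. The non-oscillating part of the source.}
Put $Q_h=i\int U(-t)S(t)\,dt$, and let $\varphi$ be radial with $\norm{\varphi}_{H^d}\le1$. Then $U(t)\varphi$ is bounded and Lipschitz in $(t,x)$. In the variables of Proposition \ref{P1} (iii), the phase of $S$ is
\[
 \frac{|x|^2}{2t}=\frac{r^2}{2(h-\tau)}=\frac{r_l^2}{2h}+X+\frac T2+O(h^{1-4\eta}).
\]
Here $r_l^2/2h\in2\pi\Z$ by our choice of $h$. Also, $dt\,dx=(t/h)^{d+2}ds\,dy$ and $ds\,dr=h^3r_l^{-3}dX\,dT$. The cutoff $\vartheta$ equals $1$ for $X^2+|T|\le h^{-2\eta}$, and each $T$-derivative of it or of $f(1+X^2+iT)$ gains a factor $(1+X^2+|T|)^{-1}$. So inserting it in \eqref{c} changes the integral by less than any power of $h$. Using \eqref{S} for the errors, we obtain
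\[
 \int Q_h\overline\varphi\,dx=i\iint S\,\overline{U(t)\varphi}\,dx\,dt=\int\overline\varphi\,dQ^{(n)}+O(h^{\nu/2-6\eta}),
\]
where
\[
 Q^{(n)}=i\fc\sum_l\frac\pi{nr_l}\,r_l^{-2}\omega_*(r_l)^p\,dS_l
\]
and $dS_l$ is the surface measure on $|x|=r_l$. We interpolate this $H^{-d}$ bound with \eqref{S2} for $\mu=(1+\epsilon)/2$. For small $\eta$ we get
\begin{equation}\label{Qh}
 \norm{Q_h-Q^{(n)}}_{H^{-\sigma}}\lesssim h^{c_0},
\end{equation}
where $c_0>0$ does not depend on $\eta$.

Since $r_{l+1}-r_l=\pi/(nr_l)$ up to an error $Cn^{-2}$, the measure $Q^{(n)}$ is a Riemann sum for $Q$. Radial $H^\sigma$ functions are H\"older continuous on $1\le|x|\le2$. Therefore
\begin{equation}\label{Qn}
 \norm{Q^{(n)}-Q}_{\cH}\to0\qquad(n\to\infty).
\end{equation}

\emph{Step 2. The potential.}
Write $w_1=\cT v$, so that $\cL v=-\gamma Vv-\gamma\vartheta f(b)$ on $[-2h,0)$. By \eqref{S} and Gronwall's lemma,
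\[
 M_0:=\norm{v}_{L^\infty L^2}+\norm{\cL v}_{L^1L^2}\lesssim A^{-1}h^{-1/2-6\eta}.
\]
We have $Vv=V_1v+V_2\bar v$ with radial functions $V_1,V_2$.

The first term becomes $\Theta V_1(s,hx/t)w_1$. As $H^\sigma(\R)$ is an algebra, Proposition \ref{P1} (iv) gives $\norm{V_1\varphi}_{\dot H^\sigma}\lesssim\Lambda(\norm{\varphi}_{\dot H^\sigma}+\norm{\varphi}_{L^2})$ for radial $\varphi$. The inequality persists when $V_1$ is dilated by the factor $t/h\ge1/2$. By duality,
\begin{equation}\label{V1}
 \norm{\Theta V_1w_1}_{L^1H^{-\sigma}}\lesssim h^\nu\Lambda\norm{w_1}_{L^\infty H^{-\sigma}}.
\end{equation}

The second term is non-resonant. Let $\Pi=\psi(8|s||\nabla|)$. We remove its high frequencies by a normal form, in the sense of \cite{Sh}. The multiplier $\cP=\Delta^{-1}(1-\Pi)$ satisfies, in operator norm on $L^2$,
\[
 \norm{\cP}\le Cs^2,\qquad\norm{\nabla\cP}+\norm{\partial_s\cP}\le C|s|.
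\]
Put $\Xi=\gamma V_2\cP\bar v$. Since $\cL\bar v=\Delta\bar v-\overline{\cL v}$, we have $\cL\Xi=\gamma V_2(1-\Pi)\bar v+G$, where
\[
 G=-\gamma V_2\cP\overline{\cL v}+i\partial_s(\gamma V_2\cP)\bar v+\gamma\nabla V_2\cdot\nabla\cP\bar v+\tfrac12\gamma(\Delta V_2)\cP\bar v.
\]
Now $\gamma|s|\le h^\nu$, $|\gamma'|\le\gamma/|s|$, and $\rho\ge\rho_0:=(|\tau|+h^2)^{1/2}\ge|s|/2$. Hence Proposition \ref{P1} (iv) yields
\begin{equation}\label{NF}
\begin{aligned}
 \norm{\Xi}_{L^\infty L^2}+\norm{G}_{L^1L^2}
 &\lesssim h^\nu M_0\Big(h+\Lambda^2\int_{-2h}^0\frac{ds}{\rho_0}\Big)\\
 &\lesssim h^{\nu+1/2}\Lambda^2M_0.
\end{aligned}
\end{equation}

The low frequencies do not have time to reach the origin. Indeed, the identity $-i\nabla\cT g=h^{-1}\cT(U(s)yU(-s)g)$ gives
\[
 \norm{\cT g}_{H^{-\sigma}}=A\norm{\jb{y/h}^{-\sigma}U(-s)g}_{L^2}.
\]
Let $\Pi'=\psi(4|s||\nabla|)$. By non-stationary phase, the kernel of $U(-s)\Pi'$ has norm $O(|s|)$ in $L^1(|y|\ge5/8)$. If $g$ is supported in $\cO$, we treat $|y|\le1/8$ and $|y|\ge1/8$ separately and find $\norm{\cT\Pi'g}_{H^{-\sigma}}\lesssim Ah^\sigma\norm{g}_{L^2}$. Since $\Pi'\Pi=\Pi$, the usual commutator estimate gives
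\[
 \norm{(1-\Pi')(V_2\Pi\bar v)}_{L^2}\le C|s|\norm{\nabla V_2}_{L^\infty}\norm{v}_{L^2}.
\]
Therefore
\begin{equation}\label{LF}
 \int_{-2h}^0\gamma\norm{\cT(V_2\Pi\bar v)}_{H^{-\sigma}}\,ds\lesssim Ah^{\nu+1/2}\Lambda M_0.
\end{equation}

Define $F$ by $\cL(w_1+\cT\Xi)=-S+F$, that is,
\[
 F=\frac{ds}{dt}\cT\big(G-\gamma V_1v-\gamma V_2\Pi\bar v\big).
\]
From \eqref{S2} and \eqref{V1}--\eqref{LF}, we first obtain $\norm{w_1}_{L^\infty H^{-\sigma}}\lesssim h^{-6\eta}$, and then
\begin{equation}\label{F}
 \norm{F}_{L^1H^{-\sigma}}+\norm{\cT\Xi}_{L^\infty L^2}\lesssim h^{\nu-7\eta}.
\end{equation}

\emph{Step 3. Weights.}
Note that $f(b)=Vb/p$. By Proposition \ref{P1} (ii), (iv) and Gronwall's lemma, $\norm{(h\nabla)^jv}_{L^2}\lesssim1$ for every $j$. The formulas for $G$ and $F$ then show that
\[
 \norm{J^jS}_{L^1L^2}+\norm{J^jF}_{L^1L^2}+\norm{J^j\cT\Xi}_{L^\infty L^2}\lesssim h^{-3d}.
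\]
The exponent does not depend on $j$. A smooth cutoff at $|x|=h^{-\eta}$ gives
\[
 \norm{\varphi}_{\cH}\lesssim h^{-20d\eta}\big(\norm{\varphi}_{H^{-\sigma}}+h^{j\eta}\norm{\jb{x}^j\varphi}_{L^2}\big)
\]
for large $j$, and likewise with $\sigma$ replaced by $0$. For small $\eta$, we deduce from \eqref{S2}, \eqref{Qh} and \eqref{F} that $\norm{U(-t)S}_{L^1\cH}\lesssim h^{-21d\eta}$, and that
\[
 \norm{Q_h-Q^{(n)}}_{\cH},\quad\norm{U(-t)F}_{L^1\cH},\quad\norm{U(-t)\cT\Xi}_{L^\infty\cH},\quad\norm{[\cT\Xi]}_{L^\infty L^2}
\]
are all $O(h^c)$ for some $c>0$.

For $t\ge2h$ we have
\[
 R_0=U(t)(Q_h-Q)-i\int_{h/2}^tU(t-t')F(t')\,dt'-\cT\Xi.
\]
The bound in $\cH$ now follows from \eqref{Qn}. So does the bound in $Y(2h,1)$, by Lemma \ref{free} (i), Minkowski's inequality, and the fact that $\cT\Xi$ vanishes for $|x|<3/8$. On $(h/2,2h)$, the same lemma bounds the $L^q_t$ norm by $O(h^{-21d\eta})$, and H\"older's inequality gains $h^{1/q_1-1/q}=h^{\epsilon/2}$. This suffices for small $\eta$. \qed

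\section{Proof of Proposition \ref{P3}}\label{sec:short}
\emph{Step 1. Before the emission.}
On $[-\delta,-2h]$ we have $\vartheta=0$ and $\gamma\le h^{-1}$. Let $(q,p+1)$ be an admissible pair, and let $y_*$ be the norm of $|v|+h|\nabla v|$ in $L^\infty L^2\cap L^qL^{p+1}$ on an initial subinterval. Since $a<4/d$, we have $pq'\le q$. The Strichartz estimates and Lemma \ref{Mlem}, written in the variables $(s,y)$, give
\[
 y_*\lesssim h^d+h^\nu y_*+h^{-1}y_*^p.
\]
As $da>1$, a continuity argument yields $y_*\lesssim h^d$. Hence $w=u-B$ satisfies $\norm{[w](h/2)}_{L^2}\lesssim h$.

\emph{Step 2. Stability in the weak norm.}
Write $w=W_*+D$ and $D=R_0+z$. Since $R_0(h/2)=-U(h/2)Q$, we have $\norm{[z](h/2)}_{L^2}=o(1)$. By \eqref{weq}, $\cL z=G:=G_0+G_1$, where
\[
 G_0=f(W_*)-f(W_*+D),\qquad G_1=-\cV(z+W_*-U(t)Q)-\cM(w)-E_0.
\]
On an interval $[h/2,t']\subset[h/2,t_1]$, put
\[
 y_0=\norm{z}_Y,\qquad y_1=\norm{[z]}_Y+\norm{[z]}_{\widetilde Y}.
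\]
These norms are finite and continuous in $t'$ by the Strichartz bounds, since $\theta<1$ and $\sigma_2<2/q_2$. For the same reason, $\norm{[W_*]}_{Y(0,1)}\le C$.

Suppose that $y_1\le1$. Then $\norm{[D]}_Y+\norm{[w]}_Y\le C$ by Proposition \ref{P2}. On $\Omega$ we have $|x|\approx t/h$. Since $1/q_2<\sigma_2<\alpha-1$,
\[
 \norm{1_\Omega\Theta[z]}_{L^1L^2}\le Ch^{\nu+\alpha-1}\norm{t^{-1}}_{L^{q_2'}(h/2,1)}\norm{[z]}_{\widetilde Y}\le Ch^\nu.
\]
Together with Lemma \ref{Mlem} and \eqref{pr2}, this gives $\norm{[G_1]}_{L^1L^2}=o(1)$. Moreover, $G_1$ vanishes for $|x|<3/8$. We apply Lemma \ref{duhamel} to $z$ and $Jz$, and use \eqref{diff} and \eqref{pr1}:
\[
 y_0\le o(1)+Ct_1^{a/5}y_0,\qquad y_1\le o(1)+Ct_1^{a/5}y_1+Cy_0^{a/2}.
\]
Choose $t_1$ small, independently of $n$. Then $y_0=o(1)$, and hence $y_1=o(1)$. By continuity this holds on $[h/2,t_1]$, and so
\begin{equation}\label{weak}
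 \norm{[D]}_{Y(h/2,t_1)}+\norm{[G]}_{N_{\sigma_1}(h/2,t_1)}=o(1).
\end{equation}
In particular, $[G]$ is $o(1)$ in $L^1_{t,x}$ on $|x|\le1$.

\emph{Step 3. Gain of regularity at positive times.}
For $t_1/4\le t'\le t_1/2$, let $\cG(t')=\norm{[G]}_{N_0(t',t_1)}$. By \eqref{diff}, \eqref{pr3} and \eqref{weak},
\begin{equation}\label{cG}
 \cG(t'')\le o(1)+Ct_1^{a/5}\norm{|x|^{2a-1}[D]}_{L^2(t'',t_1;L^2(|x|\le1/4))}.
\end{equation}
For each $n$, the right side is finite by the Strichartz bounds.

Let $t'<t''$. On the region in \eqref{cG}, $[R_0]$ is $o(1)$ in $L^\infty$, by Proposition \ref{P2} and Lemma \ref{free} (ii). The part of $z$ and $Jz$ generated by the source in $\{t\le t',\ |x|\le1/4\}$ is bounded in $L^\infty$ by $o(1)(t''-t')^{-d/2}$, by the dispersive estimate. The second estimate of Lemma \ref{duhamel} applies to the rest. Decreasing $t_1$ if necessary, we arrive at
\[
 \cG(t'')\le\tfrac12\cG(t')+o(1)(t''-t')^{-d/2}.
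\]
We iterate this along the times $(1+1/j)t_1/4$, $j\ge1$. Since $\cG$ is bounded for each $n$ and $\sum_j2^{-j}j^d<\infty$, we conclude that $\cG(t_1/2)=o(1)$.

\emph{Step 4. The decomposition.}
Let $\chi=\psi(4|x|)$ and
\[
 R_1(t)=-i\int_{h/2}^{t_1/2}U(t-t')\chi G(t')\,dt'.
\]
Then $[R_1]\in L^\infty L^2$ by the Strichartz estimates. We have $[\chi G]\le C[G]$. By \eqref{weak} and Lemma \ref{duhamel}, $R_1$ and $JR_1$ are $o(1)$ in $H^{-\sigma_1}$. Lemma \ref{free} (iii) now gives $\sup_{t\ge t_1}\norm{R_1}_{\sigma_2,t}=o(1)$.

Finally, $(W-W_*)(t_1)=(z-R_1)(t_1)$ is generated by the datum $z(h/2)$ and the source $G'=G-1_{t\le t_1/2}\chi G$. By \eqref{weak} and Step 3, $\norm{[G']}_{N_0}=o(1)$. The second estimate of Lemma \ref{duhamel} completes the proof. \qed

\section{Proof of main result}\label{sec:main}
The trapping lemma is obtained by combining the pseudo-conformal law with a localized virial identity for radial solutions, of the kind used by Ogawa and Tsutsumi \cite{OT} to prove blow-up.

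\begin{proof}[Proof of Lemma \ref{trap}]
Write $W(t,x)=t^{-d/2}e^{i|x|^2/2t}g(t,x/t)$, and define $\tilde e$ from $e$ in the same way. Then $\norm{\nabla g}_{L^2}=\norm{JW}_{L^2}$ and
\[
 i\partial_tg+\frac1{2t^2}\Delta g+t^{-\alpha}f(g)=\tilde e.
\]
For $L\ge1$, let $\Phi(y)=\int_0^{|y|}r\psi(r/L)\,dr$. This function equals $|y|^2/2$ for $|y|\le L$ and is constant for $|y|\ge2L$. It satisfies $\nabla^2\Phi\le\mathrm{Id}$, and hence $|\nabla\Phi|^2\le2\Phi$. Define
\[
 \cF(t)=\int\Big(\frac{|\nabla g|^2}{2t^2}+\frac{\nabla\Phi}t\cdot\operatorname{Im}(\bar g\nabla g)+\Phi|g|^2\Big)dy-\frac2{p+1}\norm{W}_{L^{p+1}}^{p+1}.
\]
The integrand is nonnegative. So it suffices to bound the mass and to keep $\cF$ below a negative constant. If $\Phi$ is replaced by $|y|^2/2$, then $\cF$ becomes $E(W)$. Therefore $\cF(t_1)\le E(W_1)/2$ if $L$ is large and then $\varepsilon_0$ is small.

Suppose that $\cF\le0$ and $\norm{W}_{L^2}\le\norm{W_1}_{L^2}+1$ up to some time. The Gagliardo--Nirenberg inequality gives $\norm{W}_{L^{p+1}}^{p+1}\le C(t^{-1}\norm{\nabla g}_{L^2})^\alpha$. Since $\alpha<2$, it follows that $\norm{W}_{*,t}\le CL$. The energy and virial identities, justified by the usual regularization, give
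\begin{align*}
 \cF'={}&-\frac1{t^3}\int(\mathrm{Id}-\nabla^2\Phi)\nabla g\cdot\nabla\bar g\,dy-\frac1{4t^3}\int\Delta^2\Phi\,|g|^2\,dy\\
 &+\frac a{(p+1)t^{\alpha+1}}\int(d-\Delta\Phi)|g|^{p+1}\,dy+\mathcal R.
\end{align*}
Here $\mathcal R$ is the derivative of $\cF$ with respect to $g$ in the direction $-i\tilde e$. Since $\norm{e}_{L^{p+1}}\le C\norm{e}_{*,t}$, we have $|\mathcal R|\le C_L\Psi$.

The first term is nonpositive. The third integrand is supported in $|y|\ge L$, where the radial Sobolev inequality gives
\[
 |g|^a\le CL^{-\beta}(\norm{g}_{L^2}\norm{\nabla g}_{L^2})^{a/2}\le CL^{a-\alpha}t^{a/2}.
\]
Thus
\[
 \cF'\le CL^{-2}t^{-3}+CL^{a-\alpha}t^{-1-\beta}+C_L\Psi,\qquad\frac d{dt}\norm{W}_{L^2}\le C_L\Psi.
\]
Choose $L$ large and then $\varepsilon_0$ small. We obtain $\cF\le E(W_1)/4$ and $\norm{W}_{L^2}\le\norm{W_1}_{L^2}+1/2$. By continuity, these bounds hold for all $t\ge t_1$.
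\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
Let $u$ be as in Proposition \ref{P3}, and put $R=R_0+R_1$. We apply Lemma \ref{trap} to $W=u-B-R$ and $W_1=W_*(t_1)$. Note that $E(W_1)=E(Q)<0$. By \eqref{weq},
\[
 e=f(W)-f(W+R)-\cM(W+R)-\cV(W+R_1-U(t)Q)-E_0.
\]
Propositions \ref{P2} and \ref{P3} and Lemma \ref{free} (ii) give $\sup_{t\ge t_1}\norm{R}_{\theta,t}=o(1)$. Using \eqref{radial} for $|x|\ge t$, we deduce that
\begin{equation}\label{R1}
 |R|^a\le o(1)t^{-\alpha}\jb{x/t}^{a\theta-\beta},\qquad\norm{|R|^a[R]}_{L^2}\le o(1)t^{-\alpha}.
\end{equation}
We also have
\begin{equation}\label{R2}
 \norm{|W|^a[R]}_{L^2}\le o(1)t^{-\beta}\norm{W}_{*,t}^a.
\end{equation}
On $|x|\le t$, this follows from H\"older's inequality and the $L^\infty$ bound on $[R]$. On $|x|\ge t$, it follows from $|W|^a\le C|x|^{-\beta}\norm{W}_{*,t}^a$. By \eqref{diff}, \eqref{R1} and \eqref{R2},
\[
 \norm{f(W+R)-f(W)}_{*,t}\le o(1)(t^{-\alpha}+t^{-1-\beta})(1+\norm{W}_{*,t}).
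\]

Lemma \ref{Mlem} gives, on $\Omega$,
\begin{align*}
 |\cM(W+R)|&\lesssim\Theta|W|+|R|^p,\\
 [\cM(W+R)]&\lesssim\Theta[W]+(|R|^a+|W|^a)[R]+\cE.
\end{align*}
There $|x|/t\approx1/h$, so the $L^2$ bounds in \eqref{R1} and \eqref{R2} gain a factor $h^{1/5}$. This absorbs the dependence of the implicit constants on $n$. Finally, $\Theta\le h^\nu t^{-\alpha}$ and
\[
 \Theta\norm{1_\Omega[R_1]}_{L^2}\le C\Theta h^{-\sigma_2}\le Ch^\nu t^{-\alpha}.
\]
Hence the hypothesis of Lemma \ref{trap} holds for large $n$, with
\[
 \Psi=o(1)(t^{-\alpha}+t^{-1-\beta})+O\big(\norm{\cE}_{L^2}+\norm{[E_0]}_{L^2}\big).
\]

For such $n$, $\norm{W(t)}_{L^{p+1}}$ is bounded below. The function $B+R=u-W$ is bounded in $L^2$, and it tends to zero in $L^\infty$ as $t\to\infty$ by \eqref{R1}. So $u$ satisfies \eqref{nodecay}.

The function $h^{2/a}u(h^2/\delta+h^2t,hx)$ also solves \eqref{NLS} and satisfies \eqref{nodecay}. Its initial value is
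\[
 h^{\nu/a}\delta^{d/2}e^{i\delta|x|^2/2}(b+v)(-\delta,\delta x).
\]
Let $u_0$ be this function for $v(-\delta)=0$. It is radial, smooth and compactly supported. By Proposition \ref{P1} (i),
\[
 \norm{u_0}_{H^{m,m}}\lesssim h^{\nu/a-m\eta},
\]
which is less than $\varepsilon$ for large $n$, provided that $\eta<\nu/(am)$. Every radial datum sufficiently close to $u_0$ in $\Sigma$ corresponds to $\norm{v(-\delta)}_{H^1}\le h^d$, so it is covered as well.

If such a solution scattered, its final state would lie in $H^1$, since the solution is bounded in $H^1$. The Gagliardo--Nirenberg inequality and the decay of free waves would then give $\norm{u(t)}_{L^{p+1}}\to0$, contrary to \eqref{nodecay}.
\end{proof}

\appendix
\section{Non-vanishing of the coefficient $\fc$}\label{app}
\begin{lemma}
The constant $\fc$ in \eqref{c} is not zero for $0<a<2$.
\end{lemma}
\begin{proof}
Put $z=1+X^2+iT$ and
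\[
 \fc(\lambda_1,\lambda_2)=\iint z^{-\lambda_1}\bar z^{-\lambda_2}e^{i(X+T/2)}\,dX\,dT.
\]
Integration by parts in $T$ makes this an entire function of $(\lambda_1,\lambda_2)$, and $\fc=\fc(-1-a/2,-a/2)$. When $\lambda_1$ and $\lambda_2$ have large real parts, we insert
\[
 z^{-\lambda}=\frac1{\Gamma(\lambda)}\int_0^\infty e^{-z\xi}\xi^{\lambda-1}\,d\xi
\]
and the same formula for $\bar z$. We use Fourier inversion in $T$ and compute the Gaussian integral in $X$. This gives
\[
 \fc(\lambda_1,\lambda_2)=\frac{2\pi^{3/2}}{\Gamma(\lambda_1)\Gamma(\lambda_2)}\int_0^\infty\xi^{\lambda_2-1}H(\xi)\,d\xi,
\]
where
\[
 H(\xi)=(\xi+\tfrac12)^{\lambda_1-1}e^{-\varrho}\varrho^{-1/2}e^{-1/(4\varrho)},\qquad\varrho=2\xi+\tfrac12.
\]
The formula extends to all $\lambda_1$. It continues analytically to $-1<\operatorname{Re}\lambda_2<0$ once $H(\xi)$ is replaced by $H(\xi)-H(0)$.

The function $\varrho^{-1/2}e^{-1/(4\varrho)}$ decreases for $\varrho\ge1/2$. So $H$ is strictly decreasing when $\lambda_1=-1-a/2$, and the continued integral is negative. The factors $1/\Gamma(-1-a/2)$ and $1/\Gamma(-a/2)$ are not zero.
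\end{proof}

\end{document}
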